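\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,a4wide}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheoremstyle{quoted}{3pt}{3pt}{\itshape}{\parindent}{\bfseries}{.}{ }{\thmnote{#3}}
\theoremstyle{quoted}
\newtheorem*{Quoted}{}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\F}{\mathcal F}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ch}{\operatorname{ch}}

\begin{document}

\title[Purely Inseparably Uniruled Surfaces]{Purely Inseparably Uniruled Surfaces in Large Characteristic}
\author{Claude}
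\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in large characteristic the general supersingular K3 surface of Artin invariant at least $3$ is not purely inseparably uniruled, and that its only purely inseparable isogenies are the powers of Frobenius. This disproves the conjectured structure theorem that all supersingular K3 surfaces are purely inseparably isogenous. We also show that a purely inseparably uniruled surface of general type comes from a product of curves or from the bidisc, once the characteristic is large compared with $c_1^2$.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section*{Introduction}

Over the complex numbers, uniruled surfaces are ruled and unirational surfaces are rational. Zariski discovered in 1958 that both statements fail in characteristic $p>0$. Since then, most counter-examples have been obtained by dividing a ruled surface by vector fields. Liedtke \cite{Li1} turned this into a systematic construction that starts from products of curves. The resulting surfaces are \emph{purely inseparably uniruled}, i.e.\ they receive a dominant and purely inseparable rational map from a ruled surface.

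Which surfaces arise in this way? The degree of the map is not bounded, and the cuspidal rational curves that it produces can have arbitrarily many base points. So it is hard to exclude such a map when cohomology and fundamental group permit it.

The classical test case is that of supersingular K3 surfaces. Those of Artin invariant $\sigma$, where $1\le\sigma\le10$, depend on $\sigma-1$ moduli, and they are Kummer surfaces if and only if $\sigma\le2$ \cite{Ar1,Og1}. Artin, Rudakov, Shafarevich and Shioda conjectured that all of them are unirational. Purely inseparable parametrisations exist for $p=2$, for $p=3$ and $\sigma\le6$ \cite{RS2}, and for $p=5$ and $\sigma\le3$ \cite{PS}. Katsura and Sch\"utt \cite{KS} found more examples in infinitely many characteristics.

Rudakov and Shafarevich \cite[Question 8]{RS2} asked whether all supersingular K3 surfaces are related by isogenies. Liedtke \cite{Li2} announced that for $p\ge5$ any two of them are related by \emph{purely inseparable isogenies}, i.e.\ by dominant and purely inseparable rational maps. Bragg and Lieblich \cite{BL2} showed that the inseparable multisections used in his proof do not exist in general. This did not exclude isogenies of a different origin. Recently, Zou \cite{Zo} proved unirationality for $\sigma\le9$ by another method.
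\medskip

In this paper, we show that the purely inseparable picture is wrong in all but finitely many characteristics.

\begin{Quoted}[Theorem \ref{main}]
There exists a constant $p_0$ such that for $p\ge p_0$ and $3\le\sigma\le10$ the moduli space of supersingular K3 surfaces of Artin invariant $\sigma$ has a dense open subset $U_\sigma$ with the following property. If $X\in U_\sigma$, then every pencil of curves of geometric genus at most $1$ on $X$ is a non-isotrivial elliptic fibration. In particular, $X$ is not purely inseparably uniruled.
\end{Quoted}

Such surfaces exist already over $\overline\FF_p$. For $3\le\sigma\le9$ they are unirational by Zou's theorem, but none of their parametrisations is purely inseparable. Moreover, their purely inseparable isogeny classes are as small as possible:

\begin{Quoted}[Theorem \ref{rigid}]
Let $p\ge p_0$ and $X\in U_\sigma$. Then every purely inseparable isogeny between $X$ and a K3 surface, in either direction, is a power of Frobenius followed by an isomorphism. In particular, $X$ is not purely inseparably isogenous to a Kummer surface.
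\end{Quoted}

Here, the bound $\sigma\ge3$ is optimal.
\medskip

For surfaces of general type, our method shows that the use of products of curves is almost unavoidable in large characteristic.

\begin{Quoted}[Theorem \ref{general}]
Given $c$, let $p$ be sufficiently large. Then every purely inseparably uniruled minimal surface of general type with $c_1^2\le c$ is birational to a quotient $(C_1\times C_2)/G$ by a diagonal action of a finite group of order prime to $p$, or to a reduction of one of finitely many quotients of the bidisc.
\end{Quoted}

Let us indicate the proofs. A pencil of rational curves defines a foliation whose canonical class is not pseudo-effective on some blow-up. If such foliations lie in a bounded family, we can pass to characteristic zero and use the classification of foliated surfaces. McQuillan \cite{Mc2} used this idea for surfaces with big cotangent bundle, where boundedness comes from symmetric differentials. Our main task is to prove boundedness on K3 surfaces, where this source is not available. We show that all but boundedly many singularities of the foliation are radial. If its degree is large, an instability argument in the style of Bogomolov and Reider then gives a connection with few poles for which the leaves are geodesics. This leads to a contradiction.

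The constant $p_0$ is not effective. Our results do not decide whether surfaces with $\sigma=10$ are unirational, and they do not exclude isogenies with a non-trivial separable part.

\section{Pencils and foliations}

In this section we attach foliations to pencils of small genus and derive a numerical condition on their singularities. Ground fields are algebraically closed, and surfaces are smooth and projective unless stated otherwise.

\subsection*{Negative foliations}
A \emph{foliation} on a surface $X$ is a saturated invertible subsheaf $\F\subset T_X$, and $K_\F$ denotes its dual. Let $\delta$ generate $\F$ near a point $q$ with local coordinates $x,y$. We put $I_q=(\delta x,\delta y)$ and denote by $\mu_q$ the colength and by $\nu_q$ the order of this ideal. The point $q$ is \emph{singular} if $\mu_q>0$. A singular point is \emph{radial} if the linear part of $\delta$ is a non-zero multiple of $x\partial_x+y\partial_y$. Computing $c_2(T_X\otimes K_\F)$ gives
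\begin{equation}\label{chern}
\sum_q\mu_q\,=\,c_2(X)-K_X\cdot K_\F+K_\F^2 .
\end{equation}
A sequence of blow-ups $\pi:\tilde X\to X$ induces a foliation $\tilde\F$ on $\tilde X$.

\begin{Definition}
We call $\F$ \emph{negative} if $K_{\tilde\F}$ is not pseudo-effective for some $\tilde X$.
\end{Definition}

The same then holds on all higher blow-ups, so that negativity is a birational invariant.

A \emph{pencil} is a dominant rational map $f:X\dashrightarrow Z$ to a smooth curve such that $k(Z)$ is algebraically closed in $k(X)$. Let $\tilde X$ resolve $f$. Then $df\ne0$ and the general fibre $\Gamma\subset\tilde X$ is integral \cite[Chapter 7]{Ba}. The \emph{genus} of the pencil is the geometric genus of $\Gamma$, and its foliation is $\ker df$. A purely inseparably uniruled surface has a pencil of genus $0$: if $k(X)\subset k(C)(t)$ is purely inseparable, take $k(Z)=k(C)\cap k(X)$.

\begin{Lemma}\label{pencil}
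If a pencil has genus $0$, or if it has genus $1$ and $\Gamma$ is singular, then its foliation is negative.
\end{Lemma}

\begin{proof}
Let $\Gamma'$ be the normalisation of $\Gamma$. The map $\Omega_{\tilde X}\to K_{\tilde\F}$ is surjective along $\Gamma$, and its kernel is the saturation of $f^*\Omega_Z$. So the differential of $\Gamma'\to\tilde X$ induces a non-zero map $K_{\tilde\F}|_{\Gamma'}\to\Omega_{\Gamma'}$, which vanishes at the ramification points. The generic fibre is normal, hence geometrically unibranch, so there is ramification over every singular point of $\Gamma$. Thus $K_{\tilde\F}\cdot\Gamma<0$ in both cases, and $\Gamma$ is nef.
\end{proof}

\subsection*{A numerical bound}
For exceptional $\QQ$-divisors of $\pi$ we put $\langle D,D'\rangle=-D\cdot D'$ and $|D|^2=\langle D,D\rangle$. This form is positive definite, and the total transforms of the exceptional curves are an orthonormal basis. If $\mathfrak a$ is an ideal of finite colength with $\mathfrak a\OO_{\tilde X}=\OO(-E_{\mathfrak a})$, then $\langle E_{\mathfrak a},D\rangle\ge0$ for all effective $D$, and $|E_{\mathfrak a}|^2$ is the Hilbert--Samuel multiplicity of $\mathfrak a$.

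We write $K_{\tilde\F}=\pi^*K_\F-\sum_qB_q$, where $B_q$ lies over $q$. A \emph{majorant} at $q$ is an exceptional $\QQ$-divisor over $q$ on some blow-up whose pull-back to every higher blow-up is $\ge B_q$. We define
$$
e_q\,:=\,\inf\,\{\,|B|^2 : B\text{ is a majorant at }q\,\}.
$$
Locally on $\tilde X$ we have $\delta=s\tilde\delta$, where $s$ is an equation of $B_q$ and $\tilde\delta$ generates $\tilde\F$. Since $\tilde\delta x$ and $\tilde\delta y$ are regular, $E_{I_q}$ is a majorant. Hence $e_q\le\mu_q$.

\begin{Proposition}\label{bound}
Let $\F$ be negative, and let $P$ be a $\QQ$-divisor in the closed positive cone such that $K_\F-P$ is pseudo-effective. Then $P^2\le\sum_qe_q$.
\end{Proposition}

\begin{proof}
Let $B$ be a sum of majorants, one at each singular point. On a high enough blow-up there is a nef class $\gamma=\pi^*M-V$, with $V$ exceptional, such that $K_{\tilde\F}\cdot\gamma<0$. Then $M$ is nef and $|V|^2\le M^2$. By the Hodge index theorem,
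$$
0\,>\,(\pi^*P-B)\cdot\gamma\,=\,P\cdot M-\langle B,V\rangle\,\ge\,\bigl(\sqrt{P^2}-|B|\bigr)\sqrt{M^2}.
$$
Hence $P^2<|B|^2$.
\end{proof}

\section{Singularities of vector fields}

We now prove three local estimates. The first two say that $e_q$ is close to $\mu_q$ only for very mild singularities. The third one deals with the singularities that remain after a resolution in characteristic zero.

If we blow up $q$, then $B_q=\beta E$ with $\beta\ge\nu_q-1$. Applying \eqref{chern} to both surfaces, we get
\begin{equation}\label{blowup}
\sum_{q'\in E}\mu_{q'}\,=\,\mu_q+1-\beta-\beta^2 .
\end{equation}

\begin{Lemma}\label{order}
We have $\mu_q-e_q\ge\nu_q-2$.
\end{Lemma}

\begin{proof}
The majorant $\beta E+\sum E_{I_{q'}}$ has square norm $\mu_q+1-\beta$.
\end{proof}

\begin{Lemma}\label{wronski}
Let $q$ be a singular point that is not radial, and assume $p>\nu_q$. Then
$$
\mu_q-e_q\ge\tfrac13\qquad\text{and}\qquad\mu_q\le\nu_q\bigl(\nu_q+3(\mu_q-e_q)\bigr).
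$$
\end{Lemma}

\begin{proof}
We drop the index $q$ and make a general linear change of the coordinates $x,y$. Put
$$
a=\delta x,\qquad b=\delta y,\qquad w=a\,\delta b-b\,\delta a\in I^2,\qquad\mathfrak a=I^3+(w).
$$
Replacing $\delta$ by $s\delta$ multiplies $w$ by $s^3$. Therefore $\frac13E_{\mathfrak a}$ is a majorant. Put $\Pi=3E_I-E_{\mathfrak a}\ge0$ and $m=\langle\Pi,E_I\rangle$. Then
$$
9(\mu-e)\,\ge\,|3E_I|^2-|E_{\mathfrak a}|^2\,=\,\langle\Pi,3E_I+E_{\mathfrak a}\rangle\,\ge\,3m .
$$
It remains to show that $m\ge1$ and $\mu\le\nu(\nu+m)$.

Near $\pi^{-1}(q)$ the map $\psi=[a:b]$ is a morphism to $\PP^1=\PP(T_qX)$ with $\psi^*\OO(1)=\OO(-E_I)$. The strict transform $\tilde C$ of the curve $C=\{a=0\}$ is a general fibre of $\psi$, and $m=\Pi\cdot\tilde C$. As $C$ has multiplicity $\nu$, the degree of $\psi$ on each exceptional curve is at most $\nu<p$. So $\tilde C$ meets the exceptional locus transversally at general points, and these points correspond to the branches of $C$.

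For a branch, let $n$ be its multiplicity and let $r\ge n$ be its intersection number with $K_{\tilde X/X}$. Then $\sum n=\nu$. The coordinates $m_i$ of $E_I$ in the orthonormal basis satisfy $0\le m_i\le\nu$ and $\sum m_i=\sum r$. Hence
$$
\mu=\sum m_i^2\le\nu\sum r .
$$
On $C$ we have $w=-b^2a_y$. The form $dx/a_y$ is, up to sign, the residue of $dx\wedge dy/a$, so it has order $r-\ord b$ on the branch. If the branch is not tangent to $\{x=0\}$, then $\ord dx=n-1$, and its contribution to $\Pi\cdot\tilde C$ is
$$
3\ord b-\ord w\,=\,\ord b-\ord a_y\,=\,r-n+1 .
$$

Now suppose that a branch is tangent to $\{x=0\}$. Since $x$ is general, this branch meets the first exceptional curve $\PP(T_qX)$ in a general point, which is a fixed point of $\psi$. So $\psi$ is the identity on this curve. Thus there is only one such branch, and it has $r=n=1$. If there were no other branch, then $\nu=1$ and $q$ would be radial. In all cases we obtain $m\ge\sum(r-n)+1=\sum r-\nu+1$, which proves both claims.
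\end{proof}

\begin{Lemma}\label{reduced}
Let $n\ge1$. Suppose that the eigenvalues of the linear part of $\delta$ at a singular point $q$ satisfy $i\lambda_1\ne j\lambda_2$ for all $1\le i,j\le2^n$. Then $e_q\le2\mu_q^2/(n+1)$.
\end{Lemma}

\begin{proof}
As $\lambda_1\ne\lambda_2$, blowing up $q$ gives $\beta=0$ and an invariant exceptional curve with exactly two singular points. Their eigenvalues are $(\lambda_1,\lambda_2-\lambda_1)$ and $(\lambda_1-\lambda_2,\lambda_2)$, which satisfy the hypothesis for $n-1$. By \eqref{blowup}, both points have $\mu\le\mu_q$.

We blow up all singular points over $q$, for $n$ rounds in total, and obtain a surface $Y$. After each round the reduced exceptional divisor $\Theta$ is a chain, and the singular points are its nodes and one further point at each end. Put $A=K_{Y/X}+\Theta$. In the orthonormal basis, the coordinate of $A$ is $2$ for the first blow-up, $0$ for a node and $1$ for each of the $2(n-1)$ end points. So $|A|^2=2(n+1)$.

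By induction, a curve created in round $j$ has coefficient at least $j+1$ in $A$. Hence $A$ has multiplicity at least $n+1$ at each singular point $q'\in Y$ over $q$. Since $I_{q'}\supset\mathfrak m_{q'}^{\mu_q}$, the divisor $\frac{\mu_q}{n+1}A$ is a majorant.
\end{proof}

\section{Bounded families}

In this section we pass from large characteristic to characteristic zero, and we treat surfaces of general type.

A class of foliated surfaces, over varying fields, is \emph{bounded} if its members are geometric fibres of a smooth projective family of foliated surfaces over a scheme of finite type over $\ZZ$.

\begin{Lemma}\label{bounded}
Consider pairs $(X,\F)$, where $X$ is the minimal resolution of a surface $X'\subset\PP^n$ with rational double points. If $n$ and the Hilbert polynomial of $X'$ take finitely many values and $K_\F\cdot\OO(1)$ is bounded above, then these pairs are bounded.
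\end{Lemma}

\begin{proof}
The foliation is given by a torsion-free quotient of $\Omega_{X'}$ of rank $1$ and degree $K_\F\cdot\OO(1)$. By Grothendieck's lemma \cite[Lemme 2.5]{Gr}, these quotients are parametrised by a scheme of finite type over the Hilbert scheme. Now resolve the geometric generic fibres, spread out, and use Noetherian induction.
\end{proof}

\subsection*{Passage to characteristic zero}
A singularity of a complex foliation is \emph{reduced} if $i\lambda_1\ne j\lambda_2$ for all $i,j\ge1$. By Seidenberg's theorem, all singularities become reduced after blowing up. We use the classification of McQuillan and Brunella \cite{Mc1,Br2}, \cite[Chapters 8 and 9]{Br1} in the following form. \emph{If $\F$ has reduced singularities, $K_\F$ is not big and $X$ is not uniruled, then one of the following holds:}
\begin{itemize}
\item[(a)] $\F$ is the foliation of a pencil of genus $1$;
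\item[(b)] $X$ has an isotrivial pencil of genus $1$;
\item[(c)] $X$ is dominated by an Abelian surface;
\item[(d)] $X$ is birational to $(C_1\times C_2)/G$ for a diagonal action of a finite group;
\item[(e)] $X$ is birational to a quotient of the bidisc by an irreducible lattice.
\end{itemize}
Indeed, foliations of Kodaira dimension $0$ come from global vector fields on a cover, which gives (b) or (c). Those of Kodaira dimension $1$ are elliptic fibrations, turbulent foliations or isotrivial fibrations, which gives (a), (b) or (d). The remaining ones are the Hilbert modular foliations.

Suppose we want to prove an assertion for all members of a bounded class $\mathcal C$ in large characteristic. An irreducible base that does not dominate $\operatorname{Spec}\ZZ$ involves only one prime. So, by Noetherian induction, we may assume that
\begin{equation}\label{dense}
\text{the base $S$ is integral and flat over $\ZZ$, and the members of $\mathcal C$ are dense in $S$,}
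\end{equation}
and it suffices to prove the assertion over a dense open subset of $S$. By a \emph{complex fibre} we mean the fibre defined by an embedding of the function field of $S$ into $\CC$. Fibrations, line bundles and rational maps on a complex fibre spread out over some scheme of finite type that dominates $S$. By Chevalley's theorem, they then exist on all geometric fibres over a dense open subset of $S$.

\begin{Proposition}\label{limit}
In the situation \eqref{dense}, suppose that $\F$ is negative and $K_X$ is nef for all members of $\mathcal C$. Then either some complex fibre satisfies one of \textup{(a)--(d)}, or the geometric fibres over a dense open subset of $S$ are reductions of a single surface of type \textup{(e)} defined over a number field.
\end{Proposition}

\begin{proof}
Blow up a complex fibre until the singularities are reduced, and suppose that the canonical class of the resulting foliation is big. Write it as the sum of an ample $\QQ$-divisor $H$ and an effective one. We spread out the blow-ups, this decomposition, the singular points and their eigenvalues. Choose $n$ with $2(\sum\mu_q)^2<(n+1)H^2$. After shrinking the base, the finitely many functions $i\lambda_1-j\lambda_2$ with $1\le i,j\le2^n$ are invertible. Then $\sum e_q<H^2$ on every geometric fibre by Lemma \ref{reduced}. By Proposition \ref{bound}, none of these fibres is negative, contradicting \eqref{dense}.

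Every complex fibre has nef canonical class, and so it satisfies one of (a)--(e). Suppose that all of them are of type (e). Irreducible lattices in $\mathrm{PSL}_2(\mathbb R)^2$ are arithmetic, so they form countably many conjugacy classes. Thus a complex fibre has only countably many conjugates under $\operatorname{Aut}(\CC)$. It is therefore defined over a number field \cite{GD}, and we conclude by spreading out.
\end{proof}

\subsection*{Surfaces of general type}
Here, boundedness follows directly from Proposition \ref{bound}.

\begin{Theorem}\label{general}
Given $c$, let $p$ be sufficiently large. Then every purely inseparably uniruled minimal surface of general type with $c_1^2\le c$ is birational to a quotient $(C_1\times C_2)/G$ by a diagonal action of a finite group of order prime to $p$, or to a reduction of one of finitely many quotients of the bidisc.
\end{Theorem}

\begin{proof}
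By Ekedahl \cite{Ek}, $|5K_X|$ embeds the canonical model and $h^1(5K_X)=0$. The image has degree at most $25c$. Hence $h^0(5K_X)$, $\chi(\OO_X)$ and $c_2(X)$ take finitely many values.

By Lemma \ref{pencil}, there is a negative foliation $\F$ on $X$. If $K_X\cdot K_\F>\max(0,c_2(X))$, then \eqref{chern} gives $K_\F^2>\sum\mu_q$, and $K_\F$ lies in the positive cone. This contradicts Proposition \ref{bound}. So the pairs $(X,\F)$ are bounded by Lemma \ref{bounded}. Now apply Proposition \ref{limit}, noting that (a)--(c) do not occur in general type.
\end{proof}

\section{Foliations on K3 surfaces}

The last argument gives no bound if $K_X=0$, and this section provides a substitute. Throughout, $X$ is a K3 surface with non-zero $2$-form $\omega$. We assume that $p$ exceeds an absolute constant, which we enlarge finitely many times.

A \emph{configuration} is a possibly empty union of curves on $X$ with negative definite intersection matrix. It consists of $(-2)$-curves and has $ADE$ type and rank at most $21$. We fix a common multiple $d$ of the discriminants of these finitely many types and assume $p>d$. Then contracting a configuration gives quotient singularities by groups $G_i\subset\mathrm{SL}_2$ of order prime to $p$ \cite{Ar2}.

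If $X$ is supersingular, i.e.\ of Picard number $22$, then $\NS(X)$ has discriminant $-p^{2\sigma}$. Its discriminant group is a non-split quadratic space of dimension $2\sigma$ over $\FF_p$ \cite[\S3]{Og1}. In particular,
\begin{equation}\label{rank}
\text{a sublattice of rank $\ge17$ with discriminant prime to $p$ forces $\sigma\le2$.}
\end{equation}

\subsection*{Three lemmas}
The first lemma uses Miyaoka's method of bending and breaking curves on the quotient by a foliation; compare \cite{La}.

\begin{Lemma}\label{stable}
For every foliation $\F$ on $X$, the class $L=K_\F$ is pseudo-effective. Moreover, $\Sym^2\Omega_X$ is slope semistable for every polarisation.
\end{Lemma}

\begin{proof}
We first show that every nef class $H$ satisfies
\begin{equation}\label{almost}
L\cdot H\,\ge\,-5\sqrt{H^2/(p-3)} .
\end{equation}
We may assume that $H$ is an ample divisor with $L\cdot H<0$. Then $H^0((p+1)L)=0$, so $\F$ is $p$-closed. The quotient $\varphi:X\to Y=X/\F$ is normal and $\varphi^*K_Y=(p-1)L$ \cite{RS1}. Let $H_Y$ be the ample divisor with $\varphi^*H_Y=pH$. By \cite[Theorem II.5.8]{Ko}, a general point of $Y$ lies on a rational curve of $H_Y$-degree at most $4H_Y^2/(-K_Y\cdot H_Y)$. Its reduced preimage $R$ is rational, and
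$$
H\cdot R\,\le\,\frac{4pH^2}{(p-1)|L\cdot H|},\qquad\text{hence}\qquad R^2\,\le\,\frac{25H^2}{(L\cdot H)^2}.
$$
So some such linear system $|R|$ contains a curve whose general point is an integral rational curve. The total space of this family maps separably onto $X$, because a tangent vector to $|R|$ is a non-zero section of $\OO_R(R)$. As $X$ is not separably uniruled, the normalisation of the generic member has positive arithmetic genus. By Tate's theorem \cite{Ta}, this genus is divisible by $(p-1)/2$. Thus $R^2\ge p-3$, which proves \eqref{almost}.

Suppose that $L$ is not pseudo-effective. Let $H$ be ample, and let $t>0$ be minimal such that $L+tH$ is pseudo-effective, with Zariski decomposition $P+N$. Then $P^2=0$ and $L\cdot P=-tH\cdot P$, so $P=0$ by \eqref{almost}. Let $L'$ and $H'$ be the projections of $L$ and $H$ orthogonal to the components of $N$. Then $H'$ is nef and big, and $L'=-tH'$. Hence $L'^2\ge1/d$ and $L\cdot H'=-\sqrt{L'^2H'^2}$. This contradicts \eqref{almost} for $p>25d+3$.

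Finally, $\Sym^2\Omega_X$ is the self-dual bundle of traceless endomorphisms of $T_X$. If it is unstable, it has an invertible subsheaf $M$ of positive degree. The determinant is a section of $M^{-2}$, so $M$ consists of nilpotent endomorphisms. Their kernel is a foliation $\mathcal G$ with $M\subset\mathcal G^{\otimes2}$, which contradicts the first assertion.
\end{proof}

\begin{Lemma}\label{kummer}
Let $X$ be supersingular. If $T_X$ has a connection on the complement of a configuration, then $\sigma\le2$.
\end{Lemma}

\begin{proof}
The contraction of the configuration is the coarse space of a smooth and tame Deligne--Mumford stack $\mathfrak X$ with stabilisers $G_i$. If $n_i$ are the ranks of the connected components, then, as over $\CC$,
$$
c_2(\mathfrak X)\,=\,24-\sum_i\bigl(n_i+1-1/|G_i|\bigr).
$$
The connection extends to $T_{\mathfrak X}$ across the finitely many missing points.

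Following \cite{KV}, we pass to a scheme. The stabilisers of the $\PP^2$-bundle $\PP(T_{\mathfrak X}\oplus\OO)$ are trivial outside a subset of dimension at most $1$. We embed its coarse space by a line bundle whose degree $m$ on the fibres is prime to $p$. Two general hyperplanes cut out a smooth surface with a morphism of degree $m^2$ to $\mathfrak X$. The pull-back of $T_{\mathfrak X}$ to this surface has a connection. So its Atiyah class vanishes, and $m^2c_2(\mathfrak X)\equiv0\bmod p$. Since $c_2(\mathfrak X)$ takes only finitely many values and $p$ is large, we get $c_2(\mathfrak X)=0$.

We have $n_i+1-1/|G_i|\le\frac32n_i$, with equality only for type $A_1$. So either the rank is at least $17$ and \eqref{rank} applies, or the type is $16A_1$ and $\sigma\le3$. The lattice $16A_1$ has square discriminant. If $\sigma=3$, the discriminant group of $\NS(X)$ would therefore have dimension $6$ and discriminant $-1$. It would be split, which is impossible.
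\end{proof}

\begin{Lemma}\label{elliptic}
Let $u:X\to\PP^1$ be a non-isotrivial elliptic fibration with general fibre $E$.
\begin{enumerate}
\item The only line subbundle of $T_X|_E$ of degree $\ge0$ is $T_E$.
\item A horizontal integral curve $\Gamma$ on which $du$ vanishes has geometric genus $g\ge2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The $j$-map has degree at most $24$, so it is separable. Hence $T_X|_E$ is a non-split extension of $\OO_E$ by $T_E\cong\OO_E$, which gives (1).

Let $\eta$ be a non-zero regular $1$-form on the generic fibre, with discriminant $\Delta(\eta)$. Then $\tau=\Delta(\eta)\eta^{\otimes12}$ does not depend on $\eta$. As $du=0$ on $\Gamma$, it restricts to a non-zero rational $12$-fold differential on the normalisation $\Gamma'$, which is regular over the smooth fibres.

Let $t$ be a parameter at a point of $\Gamma'$ over a singular fibre $u=0$. The fibration has a section over $k[[u]]$ and a semistable model over $k[[s]]$, where $s=u^{1/12}\in k[[t^{1/12}]]$. Choose $\eta$ to generate the relative logarithmic differentials of this model. Since $ds=0$ on our branch, $\eta$ restricts to a regular multiple of $dt/t$. Moreover, $\Delta(\eta)$ vanishes to the order of the pole of $j$. So the order of $\tau$ is at least the pole order of $j\circ u$ minus $12$.

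If $n$ is the degree of $\Gamma'\to\PP^1$, then at most $24n/p$ points lie over singular fibres. Thus
$$
12(2g-2)\,\ge\, n\deg j-288n/p\,>\,0.\qedhere
$$
\end{proof}

\subsection*{Leaves as geodesics}
Now let $\F$ be a negative foliation on $X$. By Lemma \ref{stable}, $L=K_\F$ has a Zariski decomposition $L=P+N$. The divisor $dP$ is integral. From \eqref{chern} and Proposition \ref{bound} we obtain
$$
\sum_q(\mu_q-e_q)-N^2\,\le\,24 .
$$
So $\nu_q\le26$ by Lemma \ref{order}. By Lemma \ref{wronski}, there are at most $72$ non-radial singular points, and each has $\mu_q\le26\cdot98$. Hence
\begin{equation}\label{few}
-N^2\ \text{ and }\sum_{q\text{ not radial}}\mu_q\ \text{ are bounded by absolute constants.}
\end{equation}

\begin{Proposition}\label{connection}
There is an absolute constant $c\ge1$ with the following property. If $P^2>101c$, then there exist an effective divisor $D$ with $P\cdot D\le4c$ and a connection $\nabla$ on $T_{X\setminus D}$ such that $\omega(\delta,\nabla_\delta\delta)=0$ for all local sections $\delta$ of $\F$.
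\end{Proposition}

\begin{proof}
Consider torsion-free connections on $T_X$ that preserve $\omega$. They exist locally: if $\omega=h\,dx\wedge dy$, add $\theta(u)v+\theta(v)u$ with $\theta=dh/3h$ to the flat connection $\nabla_uv$. The difference $A$ of two of them corresponds to the cubic form $v\mapsto\omega(v,A_vv)$. So they form a torsor under $\Sym^3\Omega_X$, i.e.\ they are the local lifts of $1$ in an extension
$$
0\to\Sym^3\Omega_X\to\mathcal A\to\OO_X\to0 .
$$
The expression $\omega(\delta,\nabla_\delta\delta)$ is homogeneous of degree $3$ in $\delta$ and defines a linear map $\mathcal A\to\OO(3L)$. Let $\mathcal K$ be its kernel.

On $\Sym^3\Omega_X$ this map is evaluation at $\delta$. It has kernel $\Sym^2\Omega_X(-L)$, and its image at $q$ is $I_q^3$. Modulo $I_q^3$, a lift of $1$ maps to a unit times $w=\delta x\,\delta^2y-\delta y\,\delta^2x$. We always have $w\in I_q^2$. At a radial point the quadratic terms of $w$ cancel, so that $w\in I_q^3$. Hence there is an exact sequence
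$$
0\to\Sym^2\Omega_X(-L)\to\mathcal K\to\mathfrak b\to0,
$$
where the ideal $\mathfrak b$ contains $I_q$ at every point and is trivial at the radial points. Now $2\ch_2(\mathcal K)=3L^2-192-2\operatorname{length}(\OO_X/\mathfrak b)$. By \eqref{few}, there is an absolute constant $c$ with
$$
2\ch_2(\mathcal K)\,\ge\,3(P^2+1)-c .
$$

Let $H$ be the sum of $P$ and a small ample $\QQ$-divisor, such that $Q=(L\cdot H)^2/H^2$ satisfies $|Q-P^2|\le1$ and $L\cdot H\le2Q$. We refine the Harder--Narasimhan filtration of $\mathcal K$ to one with torsion-free slope stable factors $\mathcal G_i$ of ranks $r_i$ and slopes $-t_iL\cdot H$. By Lemma \ref{stable} we have $0\le t_1\le t_2\le\dots\le1$. Moreover, $\sum r_i=4$ and $\sum r_it_i=3$.

Stable sheaves are simple, so $\chi(\mathcal G_i,\mathcal G_i)\le2$. Riemann--Roch and the Hodge index theorem give
$$
2\ch_2(\mathcal G_i)\,\le\, c_1(\mathcal G_i)^2/r_i\,\le\, r_it_i^2Q .
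$$
Summing up, we find $\sum r_it_i(1-t_i)\le c/Q$. So every $t_i$ is within $2c/Q\le1/50$ of $0$ or $1$. This forces $r_1=1$ and $t_1\le2c/Q$.

As $t_1<1$, the subsheaf $\mathcal G_1\subset\mathcal K$ injects into $\mathfrak b$. Its double dual is $\OO(-D)$ with $D$ effective and $P\cdot D\le H\cdot D=t_1L\cdot H\le4c$. The inclusion extends to $\OO(-D)\to\mathcal A$, and this is the required connection.
\end{proof}

\subsection*{Boundedness}
We can now prove the main result of this section.

\begin{Proposition}\label{k3bounded}
Consider supersingular K3 surfaces $X$ in large characteristic with $\sigma\ge3$ and without isotrivial elliptic fibrations. Let $\F$ be the foliation of a pencil of genus at most $1$ on $X$ that is not an elliptic fibration. Then $K_\F$ is big, and these pairs $(X,\F)$ are bounded.
\end{Proposition}

\begin{proof}
If the general fibre $\Gamma\subset\tilde X$ were smooth of genus $1$, it would miss the exceptional curves by adjunction, and the pencil would be an elliptic fibration. So $\F$ is negative by Lemma \ref{pencil}. We claim that $0<P^2\le(52c)^2$. Granting this, $|3dP|$ maps $X$ birationally onto a surface with rational double points \cite{SD}, and Lemma \ref{bounded} applies because $L\cdot P=P^2$. We have to exclude three cases.
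\smallskip

\emph{Case 1: $P=0$.} On the complement of the configuration $\operatorname{Supp}N$, the bundle $L$ is torsion of order dividing $d$. The associated \'etale cyclic cover carries a non-zero $1$-form $\omega(\delta,-)$. We normalise the contraction of the configuration in this cover. The singularities of the resulting surface are quotients by subgroups of the $G_i$. Its minimal resolution $Y$ has trivial canonical bundle, and the $1$-form is regular on $Y$ because these groups have order prime to $p$.

K3 surfaces have no $1$-forms \cite{RS1}, so $Y$ is an Abelian surface. The connection on $T_Y$ whose horizontal sections are the invariant vector fields is preserved by all automorphisms. So it descends to $X\setminus\operatorname{Supp}N$, contradicting Lemma \ref{kummer}.
\smallskip

\emph{Case 2: $P\ne0$ and $P^2=0$.} Then $P$ is a multiple of the fibre $E$ of an elliptic fibration $u$, and $L\cdot E=0$. By Lemma \ref{elliptic}(1), $\F=\ker du$. So $du$ vanishes on $\Gamma$, which is not a fibre of $u$. This contradicts Lemma \ref{elliptic}(2).
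\smallskip

\emph{Case 3: $P^2>(52c)^2$.} Take $D$ and $\nabla$ from Proposition \ref{connection}. By Lemma \ref{kummer}, the support of $D$ is not negative definite. So it contains a curve of non-negative square, or two $(-2)$-curves with intersection number at least $2$, or an extended Dynkin diagram. In each case it supports a nef effective divisor $D'\ne0$ with coefficients at most $6$. Then $P\cdot D'\le24c$, and $D'^2=0$ by the Hodge index theorem. We obtain an elliptic fibration with general fibre $E$ and $0<P\cdot E\le24c$.

Every curve $R$ with $P\cdot R\le4c$ is vertical, since otherwise $(2E+R)^2\ge2$ and $2P^2\le(52c)^2$. In particular, $D$ and $N$ are vertical. Thus $\nabla$ is regular along $E$, and $0<L\cdot E=P\cdot E<p$.

Let $v$ be a non-zero global vector field on $E$. Then $\nabla_vv$ is a global section of $T_X|_E$, so $\omega(v,\nabla_vv)=0$ by Lemma \ref{elliptic}(1). The map from $\F|_E$ to the normal bundle of $E$ has $L\cdot E$ zeros, counted with multiplicity. Near one of them, we extend $v$ to a frame $v,v'$ with $\omega(v,v')=1$ and write $\delta=v+hv'$. On $E$ we get
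$$
0\,=\,\omega(\delta,\nabla_\delta\delta)\,\equiv\,\omega(v,\nabla_vv)+v(h)\,=\,v(h)\pmod h .
$$
So the order of $h|_E$ at this zero is divisible by $p$. This contradicts $L\cdot E<p$.
\end{proof}

\section{Supersingular K3 surfaces}

It remains to see that the general supersingular K3 surface with $\sigma\ge3$ has none of the special structures that we have met.

\subsection*{Periods}
We recall results of Ogus \cite[\S1 and \S3]{Og1}, \cite{Og2} for $p>3$. Let $W=W(k)$, let $H=H^2_{\rm cris}(X/W)$ with Frobenius $\Phi$, and let $\Lambda=\NS(X)\otimes\ZZ_p$. Then $\Lambda=\{z\in H:\Phi z=pz\}$, and $\Phi=p\phi$, where $\phi$ acts on $\Lambda\otimes W[1/p]$ through the second factor.

The subspace $V=H/(\Lambda\otimes W)$ of $(\Lambda^\vee/\Lambda)\otimes k$ is maximal isotropic, and $V\cap\phi V\cap\dots\cap\phi^{\sigma-1}V$ is a line. It has a generator $z$ with $(z,\phi^\sigma z)=1$, and $z,\phi z,\dots,\phi^{2\sigma-1}z$ is a basis of $(\Lambda^\vee/\Lambda)\otimes k$. The numbers
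$$
a_i\,=\,(z,\phi^{\sigma+i}z),\qquad1\le i\le\sigma-1,
$$
define a bijection from the isomorphism classes of supersingular K3 surfaces of Artin invariant $\sigma$ to the $k$-points of $M_\sigma=\mathbb A^{\sigma-1}/\mu_{p^\sigma+1}$. The condition $a_1=0$ defines a divisor on $M_\sigma$.

\subsection*{Special surfaces}
Let $X$ be a K3 surface in any characteristic, and let $\eta$ generate $H^2(\OO_X)$. A \emph{skew correspondence} on $X$ is a pair of morphisms $f,g:Y\to X$ from a surface such that
$$
\int_Yf^*\omega\cup g^*\eta\,\ne\,\int_Yg^*\omega\cup f^*\eta .
$$
For example, an automorphism that multiplies $\omega$ by $\zeta\ne\pm1$ gives one. The next proof adapts Nygaard's argument for automorphisms \cite{Ny}.

\begin{Lemma}\label{skew}
A supersingular K3 surface with $\sigma\ge2$ and a skew correspondence has $a_1=0$.
\end{Lemma}

\begin{proof}
Define $\theta:H\to H$ by $(\theta\alpha,\beta)=\int_Y(f^*\alpha\cup g^*\beta-g^*\alpha\cup f^*\beta)$. This map is skew-adjoint and commutes with $\Phi$. So it acts on $\Lambda^\vee/\Lambda$ and preserves $V$.

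By Mazur's theorem, $\omega\in H/pH$ lifts to an element $\alpha$ with $\Phi\alpha\in p^2H$. Then $\alpha\in p\phi^{-1}H\subset p\Lambda^\vee\otimes W$. If $\theta$ were zero on $\Lambda^\vee/\Lambda$, we would get $\theta\alpha\in pH$, contrary to the assumption.

We have $\theta z=\epsilon z$ for some $\epsilon\in k$, hence $\theta\phi^iz=\epsilon^{p^i}\phi^iz$. So $\epsilon\ne0$. Skew-adjointness gives
$$
\epsilon+\epsilon^{p^\sigma}=0\qquad\text{and}\qquad(\epsilon+\epsilon^{p^{\sigma+1}})\,a_1=0 .
$$
If $a_1\ne0$, then $\epsilon\in\FF_p$ and $2\epsilon=0$, which is absurd.
\end{proof}

\begin{Lemma}\label{product}
A complex K3 surface of type \textup{(d)} has Picard number at least $18$ or a skew correspondence.
\end{Lemma}

\begin{proof}
Since $p_g=1$, there is exactly one irreducible character $\chi$ of $G$ in $H^0(K_{C_1})$ whose conjugate occurs in $H^0(K_{C_2})$, and both multiplicities are $1$.

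Suppose that $\chi(h)$ is not real for some $h\in G$. Let $f$ be the quotient map and $g=f\circ(h\times\mathrm{id})$, both resolved on a blow-up of $C_1\times C_2$. The form $f^*\omega$ is the invariant tensor in $\chi\otimes\bar\chi$. So $\int g^*\omega\wedge f^*\bar\omega$ is a non-zero real multiple of $\chi(h)$ or of $\bar\chi(h)$, and $\int f^*\omega\wedge g^*\bar\omega$ is its complex conjugate. Thus $(f,g)$ is skew.

Now let $\chi$ be real-valued. A real-valued character occurs in $H^1(C_i,\CC)$ twice as often as in $H^0(K_{C_i})$, and Galois conjugate characters occur in $H^1(C_i,\CC)$ equally often. By its uniqueness, $\chi$ is rational-valued. So the $G$-invariants in the tensor product of the two $\chi$-isotypic parts form a rational Hodge structure of dimension $4$. It contains $f^*\omega$, and so the transcendental lattice has rank at most $4$.
\end{proof}

\begin{Lemma}\label{isotrivial}
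For $p>3$ and $\sigma\ge3$, the surfaces with an isotrivial elliptic fibration lie in a proper closed subset of $M_\sigma$ defined over $\overline\FF_p$.
\end{Lemma}

\begin{proof}
The index of an elliptic fibration on $X$ divides $p$, because $p$ kills the discriminant group. So there is a divisor $A$ of degree $p$ on the fibre $E$ with $0<A^2\le2p$. Reflections in $(-2)$-curves make $A$ nef without increasing $A\cdot E$. Hence, for fixed $p$, these fibrations are parametrised by a scheme of finite type, and the isotrivial ones give a constructible subset of $M_\sigma$. It suffices to show that this subset misses the generic point.

Let $J$ be the Jacobian of an isotrivial fibration on $X$. It is a supersingular K3 surface. Either $X\cong J$, or $\sigma(J)=\sigma-1$ and $X$ belongs to the Artin--Tate family of $J$, which is parametrised by $\mathbb A^1$; see \cite[\S4]{Ar1}, \cite{BL1} and \cite[\S2]{Zo}.

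If $j\ne0,1728$, then $J$ has four fibres of type $\mathrm I_0^*$ and is the Kummer surface of a product of supersingular elliptic curves. Then $\sigma(J)=1$, which is impossible. So $J$ has an automorphism acting on $\omega$ with order $3$ or $4$, and $a_1(J)=0$ by Lemma \ref{skew}. Thus $J$ is defined over an algebraically closed field of transcendence degree at most $\sigma(J)-2$. In both cases, $X$ is defined over one of transcendence degree at most $\sigma-2<\dim M_\sigma$.
\end{proof}

\subsection*{Pencils}
We now put everything together.

\begin{Theorem}\label{main}
There exists a constant $p_0$ such that for $p\ge p_0$ and $3\le\sigma\le10$ there is a dense open subset $U_\sigma\subset M_\sigma$, defined over $\overline\FF_p$, with the following property. If $X\in U_\sigma$, then every pencil of genus at most $1$ on $X$ is a non-isotrivial elliptic fibration. In particular, $X$ is not purely inseparably uniruled.
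\end{Theorem}

\begin{proof}
Let $\mathcal C$ be the class of pairs $(X,\F)$ as in Proposition \ref{k3bounded} with $a_1\ne0$. It is bounded and consists of negative foliations. Consider a base $S$ as in \eqref{dense}. Its complex fibres are K3 surfaces, and we claim that none of them satisfies one of (a)--(d). In each case we spread out over a dense open subset of $S$ and get a contradiction for the members of $\mathcal C$ in it.

In case (a), $K_\F$ has degree $0$ on an elliptic fibre, although it is big. Case (b) gives isotrivial elliptic fibrations. In case (c), the complex fibre has Picard number at least $17$. After inverting the discriminant, \eqref{rank} gives $\sigma\le2$. In case (d), Lemma \ref{product} leads either to the same conclusion or to a skew correspondence. The latter spreads out, since it is defined by the non-vanishing of a function on the base, and then $a_1=0$ by Lemma \ref{skew}.

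By Proposition \ref{limit} and Noetherian induction, for $p\ge p_0$ the surfaces in $\mathcal C$ are reductions of finitely many surfaces over number fields. They give finitely many points of $M_\sigma(\overline\FF_p)$. We obtain $U_\sigma$ by removing these points, the divisor $a_1=0$ and the closed subset of Lemma \ref{isotrivial}.
\end{proof}

\subsection*{Isogenies}
Purely inseparable maps preserve the genus of a pencil. This leads to the following rigidity.

\begin{Theorem}\label{rigid}
Let $p\ge p_0$ and $X\in U_\sigma$. Then every purely inseparable isogeny between $X$ and a K3 surface $Y$, in either direction, is a power of Frobenius followed by an isomorphism. In particular, $X$ is not purely inseparably isogenous to a Kummer surface.
\end{Theorem}

\begin{proof}
Birational maps of K3 surfaces are isomorphisms. So we have to show that $k(Y)=k(X)^{p^n}$ for some $n\in\ZZ$, inside the perfect closure of $k(X)$. Replacing $Y$ by a Frobenius twist, we may assume that $k(Y)$ lies in $k(X)$ but not in $k(X)^p$. Suppose that the resulting map $\varphi:X\dashrightarrow Y$ is not birational. Then $d\varphi$ has generic rank $1$, and its kernel is a foliation $\F$.

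An elliptic fibration on $Y$ induces a pencil of genus $1$ on $X$. By Theorem \ref{main}, this pencil is a non-isotrivial elliptic fibration $u$. The map $\varphi$ is defined along its general fibre $E$, and $\varphi^*T_Y|_E$ is an extension of $\OO_E$ by $\OO_E$. So the image of $d\varphi|_E$ has degree $\le0$, and its kernel has degree $\ge0$. By Lemma \ref{elliptic}(1), we get $\F=\ker du$.

The surface $Y$ is supersingular, since it is dominated by $X$. So it has an elliptic fibration, and by \cite{Bra} it has an automorphism that fixes no non-zero divisor class. Hence $Y$ has two different elliptic fibrations. They give different fibrations $u$ and $u'$ on $X$ with $\ker du=\ker du'$. The general fibre of $u'$ now contradicts Lemma \ref{elliptic}(2).

Finally, Frobenius twists of $X$ have Artin invariant $\sigma\ge3$, so they are not Kummer surfaces.
\end{proof}

\begin{thebibliography}{Mc2}

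\bibitem[Ar1]{Ar1} M.~Artin, \emph{Supersingular K3 surfaces}, Ann. Sci. \'Ecole Norm. Sup. 7 (1974).

\bibitem[Ar2]{Ar2} M.~Artin, \emph{Coverings of the rational double points in characteristic $p$}, in: Complex analysis and algebraic geometry, Iwanami Shoten (1977).

\bibitem[Ba]{Ba} L.~B\u adescu, \emph{Algebraic surfaces}, Springer (2001).

\bibitem[BL1]{BL1} D.~Bragg, M.~Lieblich, \emph{Twistor spaces for supersingular K3 surfaces}, arXiv:1804.07282.

\bibitem[BL2]{BL2} D.~Bragg, M.~Lieblich, \emph{Perfect points on curves of genus one and consequences for supersingular K3 surfaces}, Compos. Math. 158 (2022).

\bibitem[Bra]{Bra} S.~Brandhorst, \emph{Automorphisms of Salem degree 22 on supersingular K3 surfaces of higher Artin invariant}, Math. Res. Lett. 25 (2018).

\bibitem[Br1]{Br1} M.~Brunella, \emph{Birational geometry of foliations}, IMPA Monographs 1, Springer (2015).

\bibitem[Br2]{Br2} M.~Brunella, \emph{Subharmonic variation of the leafwise Poincar\'e metric}, Invent. Math. 152 (2003).

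\bibitem[Ek]{Ek} T.~Ekedahl, \emph{Canonical models of surfaces of general type in positive characteristic}, Publ. Math. IH\'ES 67 (1988).

\bibitem[GD]{GD} G.~Gonz\'alez-Diez, \emph{Variations on Belyi's theorem}, Q. J. Math. 57 (2006).

\bibitem[Gr]{Gr} A.~Grothendieck, \emph{Les sch\'emas de Hilbert}, S\'eminaire Bourbaki, Exp. 221 (1961).

\bibitem[KS]{KS} T.~Katsura, M.~Sch\"utt, \emph{Zariski K3 surfaces}, Rev. Mat. Iberoam. 36 (2020).

\bibitem[Ko]{Ko} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer (1996).

\bibitem[KV]{KV} A.~Kresch, A.~Vistoli, \emph{On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map}, Bull. London Math. Soc. 36 (2004).

\bibitem[La]{La} A.~Langer, \emph{Generic positivity and foliations in positive characteristic}, Adv. Math. 277 (2015).

\bibitem[Li1]{Li1} C.~Liedtke, \emph{Uniruled surfaces of general type}, Math. Z. 259 (2008).

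\bibitem[Li2]{Li2} C.~Liedtke, \emph{Supersingular K3 surfaces are unirational}, Invent. Math. 200 (2015); Correction, Invent. Math. 223 (2021).

\bibitem[Mc1]{Mc1} M.~McQuillan, \emph{Canonical models of foliations}, Pure Appl. Math. Q. 4 (2008).

\bibitem[Mc2]{Mc2} M.~McQuillan, \emph{Curves on surfaces of mixed characteristic}, Eur. J. Math. 3 (2017).

\bibitem[Ny]{Ny} N.~Nygaard, \emph{Higher de Rham--Witt complexes of supersingular K3 surfaces}, Compositio Math. 42 (1980).

\bibitem[Og1]{Og1} A.~Ogus, \emph{Supersingular K3 crystals}, Ast\'erisque 64 (1979).

\bibitem[Og2]{Og2} A.~Ogus, \emph{A crystalline Torelli theorem for supersingular K3 surfaces}, in: Arithmetic and geometry II, Progr. Math. 36 (1983).

\bibitem[PS]{PS} D.~T.~Pho, I.~Shimada, \emph{Unirationality of certain supersingular K3 surfaces in characteristic 5}, Manuscripta Math. 121 (2006).

\bibitem[RS1]{RS1} A.~N.~Rudakov, I.~R.~Shafarevich, \emph{Inseparable morphisms of algebraic surfaces}, Izv. Akad. Nauk SSSR 40 (1976).

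\bibitem[RS2]{RS2} A.~N.~Rudakov, I.~R.~Shafarevich, \emph{Supersingular K3 surfaces over fields of characteristic 2}, Izv. Akad. Nauk SSSR 42 (1978).

\bibitem[SD]{SD} B.~Saint-Donat, \emph{Projective models of K-3 surfaces}, Amer. J. Math. 96 (1974).

\bibitem[Ta]{Ta} J.~Tate, \emph{Genus change in inseparable extensions of function fields}, Proc. Amer. Math. Soc. 3 (1952).

\bibitem[Zo]{Zo} H.~Zou, \emph{Rational multisections and unirationality of supersingular K3 surfaces}, arXiv:2611.26115.

\end{thebibliography}

\end{document}
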